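\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{\textbf{A vanishing theorem for the braid arrangement and Kloosterman sums to prime moduli in $\mathbb F_q[t]$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\E}{\mathbb E}
\newcommand{\kk}{\Bbbk}
\newcommand{\Ql}{\overline{\Q}_\ell}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bX}{\mathbf X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\pD}{{}^{\mathrm p}\!D}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
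\DeclareMathOperator{\Frob}{Frob}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{rem}{Remark}[section]

\begin{document}
\maketitle

{\small ABSTRACT. Consider the Kloosterman sums $\Kl(a;P)$ over $\F_q[t]$, where $q$ and $a$ are fixed and the prime $P$ varies. We study Katz's questions on their signs, distribution and automorphy. For every $q>10^{85}$ we prove that these sums cancel with a power saving, that each sign occurs for a positive proportion of primes, and that they are not the Hecke eigenvalues of a cusp form on $GL_2$. Their $k$-th moment is the one predicted by the horizontal Sato--Tate conjecture as soon as $q>(4050(k+1))^{20}$. The proof extends Settepanella's stability theorem for pure braid groups to wildly ramified local systems of higher rank.}

\section{Introduction}

Let $\F_q$ be a finite field of characteristic $p$ and $\psi$ a nontrivial additive character of it. For $g\in\F_q(t)$ let $\mathbf e(g)$ be the value of $\psi$ on the coefficient of $t^{-1}$ in the expansion of $g$ at infinity. A \emph{prime} is a monic irreducible $P\in\F_q[t]$, and $|P|=q^{\deg P}$. If $P\nmid a$, Weil's bound lets us write the normalized \emph{Kloosterman sum} as
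\begin{equation}\label{kl}
\Kl(a;P)=|P|^{-1/2}\sum_{xy\equiv a\bmod P}\mathbf e\Big(\frac{x+y}{P}\Big)=2\cos\theta_P,\qquad \theta_P\in[0,\pi].
\end{equation}

Katz \cite{K80} asked three questions about the corresponding sums over $\Z$, with $a$ fixed and the prime varying. Are they positive half of the time? Are the angles equidistributed? Are the sums the Hecke eigenvalues of an automorphic form? His \emph{horizontal Sato--Tate conjecture} predicts equidistribution for $\mu_{ST}=\frac2\pi\sin^2\theta\,d\theta$. The vertical law, in which $a$ varies, is known (see \cite{K88}). In the horizontal direction, as far as we know, neither cancellation over primes nor the existence of infinitely many sign changes has been proved. The known results concern almost prime moduli (see \cite{FM}, \cite{Xi}).

Over $\F_q[t]$, cancellation in the sum over all moduli was obtained in \cite{CPS} by spectral methods, which do not isolate the primes. In \cite{CL} Chai and Li prove the Sato--Tate law and automorphy for a different family, in which $\mathbf e(x/P)$ is replaced by $\psi(\Tr x)$. Their sums are the Frobenius traces of a single sheaf on the $t$-line. The sums (\ref{kl}), which are the ones arising from Poincar\'e series and from the circle method, depend also on the derivative $P'$ (see (\ref{res}) below), and that argument does not apply to them. The closest result we know is Ma's bound \cite{Ma} for Gauss sums to prime moduli, a problem of rank one.

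Our aim is to treat the sums (\ref{kl}) for a fixed large $q$, in any characteristic. Fix a prime $\ell\neq p$ and an isomorphism $\Ql\simeq\mathbb C$, to which weights refer. Let $\sigma$ be a lisse $\Ql$-sheaf of rank $r$, pure of weight $0$, on a dense open subset of $\A^1_{\F_q}$, and let $\lambda_\sigma(P)$ be its Frobenius trace at $P$. The constant sheaf gives $\lambda_\sigma=1$.

\begin{thm}\label{main}
There is an integer $n_\sigma$ such that for all $n\ge n_\sigma$, all $k\geq1$ and all nonzero $a\in\F_q[t]$ of degree at most $n$,
$$
\Bigg|\sum_{\deg P=n,\ P\nmid a}\lambda_\sigma(P)\,\frac{\sin (k+1)\theta_P}{\sin\theta_P}\Bigg|
\le\big(4050\,r\,(k+1)\big)^n\,q^{\frac{19}{20}n+\frac12}.
$$
\end{thm}

The sum is computed by the cohomology of a local system on the complement of the braid arrangement. Extending the methods of \cite{DPS}, Settepanella \cite{Set} showed that a rank one system with the same nontrivial monodromy around every hyperplane has no cohomology in degrees below about $n/3$. Her idea is to compare the pure braid group with its parabolic subgroups, so that vanishing in degree zero spreads to a linear range of degrees. Results of this kind for braided vector spaces are in \cite{ES} and \cite{Ma}.

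We use the same idea. Our local systems are wildly ramified, so the cell complexes used in those papers are not available. In their place we use the Lefschetz theorem to restrict to a stratum at infinity, where about $n/10$ parabolic factors appear at once. Each factor has no invariants, and so raises the first nonzero degree by one. The passage from cohomology to primes follows Sawin \cite{Saw}, and local tensor decompositions along a boundary are also used in \cite{SS}.

Write $\E_n$ for the average over the primes $P\nmid a$ of degree $n$. From Theorem \ref{main} we deduce

\begin{thm}\label{katz}
Fix $q$ and a nonzero $a\in\F_q[t]$, and let $n\to\infty$.

(i) If $k\ge1$ and $q>(4050(k+1))^{20}$, then $\E_n\Kl(a;P)^k$ tends exponentially fast to $\int(2\cos\theta)^k\,d\mu_{ST}$.

(ii) If $q>10^{85}$, then $\E_n\Kl(a;P)$ tends exponentially fast to $0$, and each sign is taken by a proportion at least $\frac18-o(1)$ of the primes of degree $n$.

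(iii) Let $q>10^{85}$, and let $\pi$ be a unitary cuspidal automorphic representation of $GL_2$ over $\F_q(t)$, of any level, with normalized Hecke eigenvalues $\lambda_\pi(P)$. Then $\E_n\Kl(a;P)\lambda_\pi(P)$ tends exponentially fast to $0$. Neither $\Kl(a;P)$ nor $-\Kl(a;P)$ equals $\lambda_\pi(P)$ for almost all $P$.

(iv) There is an absolute constant $C$ such that, for every interval $I\subset[0,\pi]$,
$$\limsup_{n\to\infty}\big|\E_n\mathbf 1_I(\theta_P)-\mu_{ST}(I)\big|\le Cq^{-1/20}.$$
\end{thm}

So the problems of cancellation, of sign changes and of automorphy are settled for every large $q$. For the distribution we obtain each moment once $q$ is large in terms of its order. We do not prove the exact Sato--Tate law, or the exact density $1/2$, for a single $q$.

\section{The local system}

Until Section 5 we work over $\kk=\overline{\F}_q$, and sheaves are constructible $\Ql$-sheaves. If $\cG$ is a sheaf on a subset of the line and $g$ is a function, $\cG(g)$ means $g^*\cG$. The Artin--Schreier sheaf is denoted by $\cL_\psi$.

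We call a lisse sheaf $\rho$ on $\Gm$ \emph{admissible} if it is tame at $0$, and the identity component of its geometric monodromy group is semisimple and fixes no nonzero vector. The dual of an admissible sheaf is admissible. We set
$$\kappa(\rho)=4\rk\rho+\Sw_\infty\rho .$$

The main example comes from the normalized Kloosterman sheaf $\cK$ (see \cite[4.1.1, 11.1]{K88}). It is lisse of rank $2$ on $\Gm$ over $\F_q$ and pure of weight $0$. Its Frobenius at $c\in\F_{q^n}^\times$ has determinant $1$ and trace
\begin{equation}\label{trace}
-q^{-n/2}\sum_{x\in\F_{q^n}^\times}\psi\big(\Tr(x+c/x)\big).
\end{equation}
It is tame at $0$, has both slopes $1/2$ at $\infty$, and has geometric monodromy group $SL_2$. Hence $\Sym^k\cK$ is admissible for $k\ge1$, and $\kappa(\Sym^k\cK)\le\frac92(k+1)$.

Fix an admissible $\rho$, an integer $d\ge1$, a nonzero $a\in\kk[t]$, a finite set $Z\subset\A^1$ containing the zeros of $a$, and a lisse sheaf $\sigma$ on $\A^1\setminus Z$. Put
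$$
\bY=\{(t_1,\dots,t_n)\in(\A^1\setminus Z)^n:\ t_i\ne t_j\text{ for }i\neq j\},\qquad
\Delta_i=\prod_{j\ne i}(t_i-t_j).
$$
Our local system on $\bY$ is
\begin{equation}\label{F}
\cF=\bigotimes_{i=1}^n\sigma(t_i)\otimes\rho\big(a(t_i)/\Delta_i^d\big).
\end{equation}
It is equivariant for the symmetric group $S_n$. If one took $a=1$, $\sigma$ constant and a Kummer sheaf in place of $\rho$, it would be the \'etale analogue of the rank one systems of \cite{Set}.

We recall four standard facts. Our convention for the perverse $t$-structure is that a lisse sheaf on a smooth variety of dimension $N$ lies in $\pD^{\ge N}$.

\medskip
\textbf{(A)} Let $R$ be a strictly henselian local $\kk$-algebra, $g$ an element of its maximal ideal and $u$ a unit. If $\rho$ is tame at $0$, then $\rho(ug)\simeq\rho(g)$ on $\Spec R[1/g]$. Indeed $u$ has a compatible system of roots of all orders prime to $p$.

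\medskip
\textbf{(B)} If $A\in\pD^{\ge N}(\PP^m)$ and $H$ is a hyperplane, then $H^i(\PP^m,A)\to H^i(H,A)$ is injective for $i<N$, and $A|_H\in\pD^{\ge N-1}(H)$ (see \cite[4.1]{BBD}).

\medskip
\textbf{(C)} Let $S$ be the henselization of the $z$-line at $0$ and $\bar\eta$ an algebraic closure of its generic point. Let $M$ be a variety over the $z$-line, $x$ a closed point over $0$, and $M_{(x)}$ the henselization at $x$. Let $j:U\to M$ be an open subset on which $z\ne0$, and $\cG$ a lisse sheaf on $U$. We call
$$\Omega=U\times_M M_{(x)}\times_S\bar\eta$$
the \emph{Milnor fibre} at $x$. The complex $R\Gamma(\Omega,\cG)$ is the stalk at $x$ of the nearby cycles of $Rj_*\cG$. It is unchanged by smooth pullback. For an external tensor product on a fibre product over the $z$-line, it is the tensor product of the complexes of the factors. This combines the K\"unneth formula for $Rj_*$ over $\bar\eta$ \cite[4.2.7]{BBD} with Gabber's K\"unneth formula for nearby cycles \cite[4.7]{Ill}. If $R\Gamma(\Omega,\cG)$ lies in degrees $\ge s$, so does $(Rj_*\cG)_x$, by the Hochschild--Serre spectral sequence.

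\medskip
\textbf{(D)} If $\cG$ is a sheaf on $\A^m$ and $i>m$, then
$$\dim H^i_c(\A^m,\cG)\le\dim H_c^{i-2}(H,\cG)$$
for a general affine hyperplane $H$. Indeed, extend $\cG$ by zero to $\PP^m$. For the inclusion $\iota$ of a general hyperplane one has $\iota^!\cG\simeq\iota^*\cG(-1)[-2]$, and the complement has no cohomology above degree $m$. This is Deligne's weak Lefschetz theorem (see \cite[Appendix]{K93}).

\medskip
The starting point of the argument is the case of degree zero.

\begin{lemma}\label{zero}
Let $m\ge3$ and $\gamma\in\kk^\times$, and let $\bY_m\subset\A^m$ be the complement of the braid arrangement. Then $\bigotimes_{i=1}^m\rho(\gamma/\Delta_i^d)$ has no nonzero $\pi_1(\bY_m)$-invariant vector.
\end{lemma}

\textbf{Proof:} For $i\ne j$ the polynomials $\Delta_i$ and $\Delta_j$ are homogeneous of the same degree. They are not proportional, since $m\ge3$, so they are algebraically independent. Thus $(\gamma/\Delta_i^d,\gamma/\Delta_j^d):\bY_m\to\Gm^2$ is dominant, and the image of $\pi_1(\bY_m)$ has finite index in $\pi_1(\Gm^2)$.

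Let $\mathfrak g$ be the Lie algebra of the monodromy group of $\rho$, and $\mathfrak h\subset\mathfrak g^m$ that of $\bigoplus_i\rho(\gamma/\Delta_i^d)$. We have shown that $\mathfrak h$ maps onto each pair of factors. So for $j\geq 2$ the kernel $\mathfrak h_j\subset\mathfrak h$ of the $j$-th projection maps onto the first factor. As in the Goursat--Ribet lemma, the iterated bracket $[\mathfrak h_2,[\mathfrak h_3,\dots]]$ of all these ideals lies in $\mathfrak g\oplus0\oplus\dots\oplus0$, and equals it because $\mathfrak g$ is perfect. This subalgebra kills no nonzero vector of the tensor product. $\qed$

\section{A stratum at infinity for the complex $Rj_*\cF$}

Let $j:\bY\to\bX=(\PP^1)^n$ be the inclusion. We are going to split certain stalks of $Rj_*\cF$ into factors, one for each cluster of coinciding coordinates.

The factor for a cluster of size $m$ at $v\in\A^1$ is defined as follows. Let $M_v$ be the affine space whose coordinates are $t_1,\dots,t_m$, the coefficients of a polynomial $u$ of degree $<m$, and $z$. Put $W=\prod_{i=1}^m(t-t_i)$. On the open set where $t_i\notin Z$ and $z\,W'(t_i)u(t_i)\neq0$ for all $i$, let
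\begin{equation}\label{Fv}
\cF_v=\bigotimes_{i=1}^m\sigma(t_i)\otimes\rho\left(\frac{a(t_i)\,z^d}{W'(t_i)^d\,u(t_i)^d}\right).
\end{equation}
Let $\Omega_v$ be the Milnor fibre at a point $x_v=(v,\dots,v,u^0,0)$ with $u^0(v)\ne0$.

\begin{lemma}\label{local}
If $v\notin Z$ and $m\ge3$, then $H^0(\Omega_v,\cF_v)=0$.
\end{lemma}

\textbf{Proof:} Since $M_v$ is smooth over the $z$-line, $(M_v)_{(x_v)}\times_S\bar\eta$ is irreducible, and so is its open subset $\Omega_v$. Hence a nonzero section of $\cF_v$ is nonzero at every point. It suffices to find a field-valued point of $\Omega_v$ over which $\cF_v$ has no nonzero section. The factors $\sigma(t_i)$ are constant on $\Omega_v$ because $v\notin Z$, so we omit them.

Let $K=\kk(\xi_1,\dots,\xi_m)$ be the function field of $\bY_m$. Let $K((\varepsilon^{\Q}))$ be the field of Hahn series and $O$ its valuation ring, which is henselian with residue field $K$. The substitution
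$$t_i=v+\varepsilon\xi_i,\qquad u=u^0,\qquad z=\varepsilon^{m-1}$$
defines a map $\Spec O\to(M_v)_{(x_v)}$. It sends the ring of $S$ injectively into the subfield $\kk((\varepsilon^\Q))$, which is algebraically closed. So the generic point of $\Spec O$ lifts to $\Omega_v$.

The arguments of $\rho$ in (\ref{Fv}) become
$$\frac{a(v+\varepsilon\xi_i)}{\Delta_i(\xi)^d\,u^0(v+\varepsilon\xi_i)^d}.$$
These are units of $O$, with residues $\gamma/\Delta_i(\xi)^d$, where $\gamma=a(v)/u^0(v)^d\neq0$. Thus the pullback of $\cF_v$ is unramified. The absolute Galois group of $K((\varepsilon^\Q))$ acts on it through its surjection onto that of $K$, and hence onto $\pi_1(\bY_m)$. The resulting representation is the one in Lemma \ref{zero}, which has no invariants. $\qed$

\medskip
Now let $x=(x_1,\dots,x_n)\in\bX(\kk)$. Let $\Sigma\subset\PP^1$ be the set of those values $x_i$ which are repeated or lie in $Z\cup\{\infty\}$. For $v\in\Sigma$ put $I_v=\{i:x_i=v\}$ and $m_v=|I_v|$. Let $J$ be the set of the remaining indices.

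\begin{prop}\label{stalk}
Suppose that $\infty\in\Sigma$, that $|J|\ge n/2$, and that $m_v\ge3$ for at least $s$ points $v\in\A^1\setminus Z$. Then $(Rj_*\cF)_x$ lies in degrees $\ge s$.
\end{prop}

\textbf{Proof:} Near $x$ we use the coordinates $t_i$ for $i\notin I_\infty$ and $w_i=1/t_i$ for $i\in I_\infty$. Put
$$F(t)=\prod_{i\notin I_\infty}(t-t_i)\prod_{i\in I_\infty}(1-w_it),\qquad z=\prod_{i\in I_\infty}(-w_i).$$
Then $z(x)=0$, while on $\bY$ we have $z\neq0$ and $\Delta_i=F'(t_i)/z$. Let $\Omega$ be the Milnor fibre at $x$. By (C) it is enough to show that $R\Gamma(\Omega,\cF)$ lies in degrees $\geq s$. We look at the factors of (\ref{F}) in three groups.

If $i\in J$, then $a(t_i)$ and $F'(t_i)$ are units at $x$. By (A) the sheaf $\rho(a(t_i)/\Delta_i^d)$ is isomorphic to $\rho(z^d)$ on $\bY\times_\bX\bX_{(x)}$, so it is constant on $\Omega$. The sheaf $\sigma(t_i)$ is constant on $\Omega$ too.

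For a finite $v\in\Sigma$ put $W_v=\prod_{i\in I_v}(t-t_i)$, and let $u_v$ be the remainder of $F/W_v$ on division by $W_v$. (A similar truncation is used in \cite{Dr}.) For $i\in I_v$ we have
$$\Delta_i=W_v'(t_i)\,u_v(t_i)/z .$$
So the product of the factors indexed by $I_v$ is the pullback of $\cF_v$ under the map $((t_i)_{i\in I_v},u_v,z)$ to $M_v$. At $x$ we have $u_v(v)\ne0$.

For $v=\infty$ put $W_\infty=\prod_{i\in I_\infty}(w-w_i)$, and let $u_\infty$ be the remainder of $\prod_{i\notin I_\infty}(1-t_iw)$ on division by $wW_\infty$. It has degree at most $m_\infty$ and constant term $1$. Since $w^nF(1/w)=W_\infty\prod_{i\notin I_\infty}(1-t_iw)$, for $i\in I_\infty$ we have
$$\Delta_i=-w_i^{2-n}\,W_\infty'(w_i)\,u_\infty(w_i)/z .$$
Let $M_\infty=\A^{2m_\infty}$ be the space of the $w_i$ and $u_\infty$, mapped to the $z$-line by $\prod(-w_i)$. The product of the factors indexed by $I_\infty$ is then the pullback of a lisse sheaf $\cF_\infty$. This sheaf lives on the open subset of $M_\infty$ where the $w_i$ are distinct and nonzero, $1/w_i\notin Z$ and $u_\infty(w_i)\ne0$. Let $\Omega_\infty$ be the Milnor fibre at the image of $x$.

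Together these maps give a map $\phi$ from a neighbourhood of $x$ to the fibre product of the $M_v$, $v\in\Sigma$, over the $z$-line. This fibre product is the affine space with coordinates $t_i$ or $w_i$ ($i\notin J$) and the free coefficients of the $u_v$. Near $x$, the set $\bY$ is the preimage of the product of the open sets above.

We claim that $\phi$ is smooth at $x$. The $t_i$ and $w_i$ with $i\notin J$ are coordinates on both sides, so we may fix them at their values at $x$. The map from $(t_i)_{i\in J}$ to the monic polynomial $h=\prod_{i\in J}(t-t_i)$ is \'etale at $x$, because these roots are distinct. Up to multiplication by fixed units, the $u_v$ are now the residues
$$h\bmod (t-v)^{m_v}\quad(v\ne\infty),\qquad w^{|J|}h(1/w)\bmod w^{m_\infty+1}.$$
Since $|J|\ge n-|J|=\sum m_v$, the Chinese remainder theorem shows that the affine-linear map $h\mapsto(u_v)_{v\in\Sigma}$ is onto. This proves the claim.

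By (C), the complex $R\Gamma(\Omega,\cF)$ is therefore a direct sum of copies of
$$\bigotimes_{v\in\Sigma}R\Gamma(\Omega_v,\cF_v).$$
All the factors lie in degrees $\ge0$. By Lemma \ref{local}, at least $s$ of them lie in degrees $\ge1$. $\qed$

\begin{thm}\label{van}
Let $s=\lfloor n/10\rfloor$. Then $H^i(\bY,\cF)=0$ for $i<s$, and $H^i_c(\bY,\cF)=0$ for $i>2n-s$.
\end{thm}

\textbf{Proof:} The dual of $\cF$ is again of the form (\ref{F}), so the second statement follows from the first by Poincar\'e duality. We may assume $s\ge1$.

Identify $\PP^n$ with the space of effective divisors of degree $n$ on $\PP^1$, and let $\varpi:\bX\to\PP^n$ be the finite quotient map. The complex $A=\varpi_*Rj_*\cF$ lies in $\pD^{\ge n}$, and $H^i(\PP^n,A)=H^i(\bY,\cF)$. Choose distinct points $v_1,\dots,v_s\in\A^1\setminus Z$ and put $N=n-3s-1$. The divisors
$$[\infty]+3[v_1]+\dots+3[v_s]+G,\qquad G\ge0,\quad\deg G=N,$$
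form a linear subspace $\Lambda$ of dimension $N\geq s$. Applying (B) $3s+1$ times, we find that $A|_\Lambda\in\pD^{\ge N}$ and that
\begin{equation}\label{inj}
H^i(\bY,\cF)\longrightarrow H^i(\Lambda,A)\quad\text{is injective for } i\le N .
\end{equation}

Let $N-\omega$ be the number of simple points of $G$ outside $Z\cup\{\infty,v_1,\dots,v_s\}$. Every other point of $G$ is multiple or lies in this finite set. So the locus with a given $\omega$ has dimension at most $N-\omega+\lfloor\omega/2\rfloor$. Let $B\subset\Lambda$ be the closure of the locus $\omega\ge2s-1$; then $\dim B\le N-s$. The $!$-restriction of $A|_\Lambda$ to $B$ lies in $\pD^{\ge N}(B)$, hence in ordinary degrees $\ge s$. Thus $H^i_B(\Lambda,A)=0$ for $i<s$.

If $\varpi(x)\in\Lambda\setminus B$, then
$$n-|J|=3s+1+\omega\le5s-1\le n/2,$$
and Proposition \ref{stalk} applies to $x$. So the stalks of $A$ on $\Lambda\setminus B$ lie in degrees $\ge s$, and $H^i(\Lambda\setminus B,A)=0$ for $i<s$. The exact sequence
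$$H^i_B(\Lambda,A)\longrightarrow H^i(\Lambda,A)\longrightarrow H^i(\Lambda\setminus B,A)$$
and (\ref{inj}) finish the proof. $\qed$

\section{Preparation for the Main Theorem}

We also need Betti numbers which grow only exponentially in $n$, with a base independent of $p$. Following Wan and Zhang \cite{WZ}, we cut down to the middle degree and then deform. The first lemma adapts an argument of Deligne \cite[\S8]{D1}.

\begin{lemma}\label{lisse}
Let $\cG_1,\dots,\cG_M$ be sheaves on $\A^1$ which are tame at $\infty$, and let $D_1,\dots,D_M$ be positive integers prime to $p$. Let $\Phi\in\kk[x_1,\dots,x_M]$ involve only monomials $\prod x_i^{e_i}$ with $\sum e_i/D_i<1$. Let $T=\A^1\times\Gm$ have coordinates $(\alpha,\beta)$, and let $\mathrm{pr}:\A^M\times T\to T$ be the projection. Then the sheaves
$$R^b\mathrm{pr}_!\Big(\bigotimes_i\cG_i(x_i)\otimes\cL_\psi\big(\alpha\Phi+\beta\textstyle\sum_i x_i^{D_i}\big)\Big)$$
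are lisse on $T$ for all $b$.
\end{lemma}

\textbf{Proof:} Put $D=\prod D_i$. The sheaves in question are direct summands of those obtained after the substitution $x_i\mapsto x_i^{D/D_i}$. So we may assume that all $D_i$ equal $D$ and that $\deg\Phi<D$.

Extend the sheaf by zero to $\PP^M\times T$. By properness it suffices to show that it is locally acyclic over $T$. A sheaf pulled back from $\A^M$ to $\A^M\times T$ has this property \cite[Th.\ finitude, 2.16]{SGA}. This settles the points of $\A^M\times T$, where the Artin--Schreier factor is lisse.

Write $x_i=X_i/X_0$ and work on the strict henselization at a geometric point with $X_0=0$. Let $I$ be the set of $i\ge1$ such that $X_i$ vanishes there. We may suppose that $1\notin I$ and normalize $X_1=1$. The argument of $\cL_\psi$ is $Q/X_0^D$, where $Q\equiv\beta\sum_{i\geq1}X_i^D$ modulo $X_0$. For $i\notin I$, fact (A) lets us replace $\cG_i(X_i/X_0)$ by $\cG_i(u/X_0)$ for any unit $u$.

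Suppose that $Q$ is a unit, and write $Q=u^D$. Replace $X_i$ by $X_i/u$ for $i\in I\cup\{0\}$. These functions vanish at the point, so we still have \'etale coordinates relative to $T$. In the new coordinates the sheaf is the extension by zero of
$$\bigotimes_{i\in I}\cG_i(X_i/X_0)\otimes\bigotimes_{i\notin I}\cG_i(1/X_0)\otimes\cL_\psi(1/X_0^D).$$

Suppose instead that $Q$ vanishes at the point. Then a second index, say $2$, is not in $I$, and $\partial Q/\partial X_2$ is a unit. We take $Q$ as a coordinate in place of $X_2$, and get the same expression with $\cL_\psi(Q/X_0^D)$ as last factor.

In both cases the sheaf is pulled back from $\A^M$ in suitable relative coordinates, so it is locally acyclic. $\qed$

\medskip
From now on $\sigma$ has rank $r$ and is lisse outside a finite set $Z_0\subset\A^1$, and $Z=Z_0\cup\{a=0\}$. After enlarging $Z_0$ we may assume that it contains a point $v_0$ at which $\sigma$ is tame. We set
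$$n_\sigma=\max\Big(10,\sum_{v\in Z_0\cup\{\infty\}}(r+\Sw_v\sigma)\Big).$$
Let $E=\bigoplus_{b=0}^n\wedge^b(\Ql^{\,n})$ be the exterior algebra of the permutation representation of $S_n$.

\begin{prop}\label{betti}
If $n\ge n_\sigma$ and $\deg a\le n$, then for every $i$
$$\dim\big(H^i_c(\bY,\cF)\otimes E\big)^{S_n}\le\big(300\,(d+1)\,r\,\kappa(\rho)\big)^n.$$
\end{prop}

\textbf{Proof:} Since $\bY$ is smooth and affine, we may assume $i=n+c$ with $0\le c\le n$. The group to be bounded is $H^i_c$ of a sheaf on the space $\A^n$ of monic polynomials $f=\prod(t-t_l)$. By $c$ applications of (D), its dimension is at most
\begin{equation}\label{mid}
\dim\big(H^{n-c}_c(\bY',\cF)\otimes E\big)^{S_n},
\end{equation}
where $\bY'\subset\bY$ is cut out by $c$ affine-linear equations $L_1(f)=\dots=L_c(f)=0$.

We rewrite (\ref{mid}) in the form of Lemma \ref{lisse}. Use the coordinate $x=1/(t-v_0)$, which is a unit on $\A^1\setminus Z$, and put $\Pi=x_1\cdots x_n$. With new variables $y_l,\lambda_l$ $(1\le l\le n)$ and $\mu_h$ $(1\le h\le c)$, set
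$$
\Phi=\sum_{l=1}^n\lambda_l\,x_l^n\,(x_l^{n-2}\Pi)^d\,\big(y_l\,a(t_l)-\Delta_l^d\big)+\sum_{h=1}^c\mu_h\,\Pi\,L_h(f).
$$
We have $x_l^{n-2}\Pi\,\Delta_l=\prod_{m\ne l}(x_m-x_l)$. So $\Phi$ is a polynomial in $M=3n+c$ variables. It has degree less than $(2d+1)n$ in the $x_l$, and degree at most $2$ in the other variables. It is invariant when $S_n$ permutes the triples $(x_l,y_l,\lambda_l)$.

On the smooth affine variety $\mathbf V=(\A^1\setminus Z)^n\times\Gm^n\times\A^{n+c}$, of dimension $M$, consider the lisse sheaf $\cG=\bigotimes_l\sigma(t_l)\otimes\rho(1/y_l)$. The coefficients of the $\lambda_l$ and $\mu_h$ in $\Phi$ vanish exactly on a copy of $\bY'$, and there $\cG$ restricts to $\cF$. Note that $y_l\neq0$ forces the $t_l$ to be distinct. Integrating out these $n+c$ variables gives, up to a Tate twist, an $S_n$-equivariant isomorphism
$$H^{n-c}_c(\bY',\cF)\simeq H^M_c(\mathbf V,\cG\otimes\cL_\psi(\Phi)).$$

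Choose $D\in\{(6d+3)n,(6d+3)n+1\}$ and $D'\in\{3,4\}$, both prime to $p$, and put
$$\Theta=\sum_l\big(x_l^{D}+y_l^{D'}+\lambda_l^{D'}\big)+\sum_h\mu_h^{D'}.$$
Let $\mathcal R^b$ be the sheaf on the $\beta$-line with stalks $H_c^b(\mathbf V,\cG\otimes\cL_\psi(\Phi+\beta\Theta))$. Artin vanishing on $\mathbf V$ gives $\mathcal R^b=0$ for $b<M$. Artin vanishing on $\mathbf V\times\A^1$ then gives
$$H^0_c(\A^1,\mathcal R^M)=H^M_c(\mathbf V\times\A^1,\cG\otimes\cL_\psi(\Phi+\beta\Theta))=0.$$
So $(\mathcal R^M\otimes E)^{S_n}$ has no section supported at $0$, and (\ref{mid}) is at most its generic rank.

Lemma \ref{lisse} applies to the family $\alpha\Phi+\beta\Theta$, because $\sigma$ is tame at $x=\infty$ and $\rho(1/y)$ is tame at $y=\infty$. So this rank may be computed at $(\alpha,\beta)=(0,1)$, where the variables separate. Consider
$$V_1=H_c^1(\A^1\setminus Z,\sigma\otimes\cL_\psi(x^D)),\qquad V_2=H^1_c(\Gm,\rho(1/y)\otimes\cL_\psi(y^{D'})),$$
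and $V_3=H^1_c(\A^1,\cL_\psi(\lambda^{D'}))$. Each of the three sheaves is totally wild at one point, so it has no compactly supported cohomology in other degrees. The Grothendieck--Ogg--Shafarevich formula gives
$$\dim V_1\le r(D-2+\deg a)+n_\sigma\le(6d+5)rn,\quad \dim V_2\le\kappa(\rho),\quad\dim V_3\le3.$$

Put $V=V_1\otimes V_2\otimes V_3$. By the K\"unneth formula the cohomology at $(0,1)$ is $V^{\otimes n}\otimes V_3^{\otimes c}$, with the permutation action twisted by the sign. Since $\wedge^b(\Ql^{\,n})$ is induced from the character $\mathrm{sgn}\boxtimes1$ of $S_b\times S_{n-b}$, the rank is
$$(\dim V_3)^c\sum_{b=0}^n\dim\big(\Sym^bV\otimes\wedge^{n-b}V\big)\le3^n\binom{2\dim V+n-1}{n}.$$
Finally we use $\binom mn\le(em/n)^n$ and $2\dim V+n\le(36d+31)\,r\kappa(\rho)\,n$, together with $3e(36d+31)\le300(d+1)$. $\qed$

\section{Proof of the Main Theorem}

We now prove Theorem \ref{main}. Suppose that $a$, $Z_0$, $\sigma$ and $\rho$ are defined over $\F_q$, and that $\sigma$ and $\rho$ are pure of weight $0$. Let $n\ge n_\sigma$ and $\deg a\le n$. No prime of degree $n$ has a root in $Z_0$, since $n>|Z_0|$.

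The quotient $U=\bY/S_n$ is the space of squarefree monic polynomials of degree $n$ with no root in $Z$. The sheaf $\cF$ descends to a lisse sheaf $\cF_0$ on $U$, pure of weight $0$. Its stalk at $f$ is the tensor product of the spaces $\sigma_\tau\otimes\rho_{a(\tau)/f'(\tau)^d}$ over the roots $\tau$ of $f$. If $f=P$ is prime, Frobenius permutes these factors cyclically. Its trace is then $\lambda_\sigma(P)\,T_\rho(P)$, where
$$T_\rho(P)=\tr\big(\Frob_{q^n}\mid\rho_{a(\tau)/P'(\tau)^d}\big)$$
for any root $\tau$ of $P$.

Let $\mathrm{St}$ be the standard $(n-1)$-dimensional representation of $S_n$. The alternating sum
$$\sum_b(-1)^b\tr(g\mid\wedge^b\mathrm{St})=\det(1-g\mid\mathrm{St})$$
equals $n$ if $g$ is an $n$-cycle, and $0$ otherwise. So the trace formula on $U$ gives
$$
n\sum_{\deg P=n,\ P\nmid a}\lambda_\sigma(P)T_\rho(P)=\sum_{b,i}(-1)^{b+i}\tr\Big(\Frob_q\Bigm|\big(H^i_c(\bY,\cF)\otimes\wedge^b\mathrm{St}\big)^{S_n}\Big).
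$$

By Theorem \ref{van}, only the degrees $n\le i\le2n-\lfloor n/10\rfloor$ occur, and there are at most $n$ of them. By Deligne's theorem \cite[3.3]{D2} the eigenvalues in degree $i$ have absolute value at most $q^{i/2}$. As $\bigoplus_b\wedge^b\mathrm{St}$ is a summand of $E$, Proposition \ref{betti} yields
\begin{equation}\label{gen}
\Bigg|\sum_{\deg P=n,\ P\nmid a}\lambda_\sigma(P)T_\rho(P)\Bigg|\le\big(300(d+1)\,r\,\kappa(\rho)\big)^n\,q^{\frac{19}{20}n+\frac12}.
\end{equation}

Take now $d=2$ and $\rho=\Sym^k\cK$. By the residue theorem, $\mathbf e(g/P)=\psi(\Tr(g(\tau)/P'(\tau)))$ for every polynomial $g$. Rescaling the variables in (\ref{kl}) by $P'(\tau)$, we get
\begin{equation}\label{res}
\Kl(a;P)=q^{-n/2}\sum_{x\in\F_{q^n}^\times}\psi\Big(\Tr\Big(x+\frac{a(\tau)}{P'(\tau)^2\,x}\Big)\Big).
\end{equation}
Comparison with (\ref{trace}) shows that $T_\rho(P)=(-1)^kU_k(\theta_P)$, where
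$$U_k(\theta)=\frac{\sin(k+1)\theta}{\sin\theta}.$$
Since $900\,\kappa(\rho)\le4050(k+1)$, the theorem follows from (\ref{gen}). $\qed$

\medskip
It remains to draw the consequences.

\medskip
\textbf{Proof of Theorem \ref{katz}:} There are $(1+o(1))q^n/n$ primes of degree $n$. So Theorem \ref{main} shows that
\begin{equation}\label{weyl}
\E_n\,\lambda_\sigma(P)U_k(\theta_P)\to0\ \text{ exponentially if }\ q>(4050\,r(k+1))^{20}.
\end{equation}

(i) The function $(2\cos\theta)^k$ is a linear combination of $U_0=1,U_1,\dots,U_k$, and the coefficient of $U_0$ is its integral against $\mu_{ST}$. Apply (\ref{weyl}) with $\sigma$ constant.

(ii) We have $16200^{20}<10^{85}$, so (i) holds for $k=1,2$. Writing $X=\Kl(a;P)$, we get $\E_nX\to0$ and $\E_nX^2\to1$. Hence $\E_nX(X+2)\to1$. On $[-2,2]$ the function $X(X+2)$ is at most $8$, and it is positive only for $X>0$. So $X>0$ for a proportion at least $\frac18-o(1)$ of the primes. The same argument applies to $-X$.

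(iii) We use the Langlands correspondence and the Ramanujan conjecture for $GL_2$, due to Drinfeld (see \cite{Laf}). They give a sheaf $\sigma$ of rank $2$, pure of weight $0$, and a real number $\nu$, such that $\lambda_\pi(P)=|P|^{i\nu}\lambda_\sigma(P)$ for almost all $P$. The factor $|P|^{i\nu}$ depends only on $n$, so (\ref{weyl}) with $k=1$ and $r=2$ gives the first claim. If $\lambda_\pi(P)=\pm\Kl(a;P)$ for almost all $P$, with a fixed sign, the same average would tend to $\pm1$ by (i).

(iv) Let $K$ be the largest integer with $4050(K+1)<q^{1/20}$. Taking $C$ large, we may assume $K\ge1$. There are even trigonometric polynomials $g^\pm$ of degree at most $K$ such that $g^-\le\mathbf 1_I\le g^+$ on $[0,\pi]$ and $\int_0^\pi(g^+-g^-)\,d\theta=O(1/K)$ (see \cite[Ch.~1]{Mon}). They are linear combinations of $U_0,\dots,U_K$. By (\ref{weyl}), $\E_ng^\pm(\theta_P)\to\int g^\pm d\mu_{ST}$, and the bound follows. $\qed$

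\begin{rem}
The estimate (\ref{gen}) was proved for every admissible $\rho$ of weight $0$, and the bounds on cohomology hold for every summand of $E$. Two further cases are the following.
\begin{itemize}
\item For $d\ge2$ the Kloosterman sheaf of rank $d$ is admissible, with $\kappa=4d+1$ (see \cite[4.1.1, 11.1]{K88}). So the hyper-Kloosterman sums
$$|P|^{-(d-1)/2}\sum_{x_1\cdots x_d\equiv a\bmod P}\mathbf e\big((x_1+\dots+x_d)/P\big)$$
cancel over primes, with a power saving, when $q>(300(d+1)(4d+1))^{20}$.
\item For $\rho=\cK$, $d=2$ and $\sigma$ constant, the trace of $\cF_0$ at $f\in U(\F_q)$ is $\mu(f)\Kl(a;f)$, where $\mu$ is the M\"obius function. Taking the trivial summand of $E$, we see that the sum of $\mu(f)\Kl(a;f)$ over $U(\F_q)$ has a power saving when $q>8100^{20}$.
\end{itemize}
\end{rem}

\end{document}
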